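\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H}
\newcommand{\n}{\mathbf n}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Makarov's theorem for continua in $\R^3$]{Note on Makarov's theorem for $p$-harmonic measure on continua in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
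Let $2<p\le 3$ and let $\mu$ be the measure associated with a positive $p$-harmonic function which vanishes on an arbitrary continuum in $\R^3$. We show that $\mu$ gives no mass to sets of Hausdorff dimension less than one. The bound is sharp, and extends to space the lower bound in Makarov's theorem on harmonic measure. For $2<p<3$ we obtain $\mu(F)\le c\,\Hs^1_\infty(F)^{3-p}$, so $\mu$ is absolutely continuous with respect to length. In the conformally invariant case $p=3$ we obtain absolute continuity with respect to a gauge of Makarov type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded open set whose complement is the union of two disjoint closed connected sets $E_0,E_1$, each having more than one point. We call $\Om$ a \emph{ring}. For fixed $p>n-1$ there is a unique continuous function $u$ on $\R^n$ with $u=0$ on $E_0$ and $u=1$ on $E_1$ which is $p$-harmonic in $\Om$, that is, a weak solution there of $\dv(|\nabla u|^{p-2}\nabla u)=0$. Its \emph{$p$-harmonic measure} is the finite positive measure $\mu$ on $E_0\cap\partial\Om$ given by
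\begin{equation}\label{1.1}
\int|\nabla u|^{p-2}\lan\nabla u,\nabla\phi\ran\,dx=-\int\phi\,d\mu
\quad\text{for }\phi\in C_0^\infty(\R^n\setminus E_1).
\end{equation}
We ask how small a set of positive $\mu$ measure can be, when nothing is assumed about $E_0$ except that it is connected.

For $n=p=2$ this is the classical question about harmonic measure in a simply connected domain. Beurling's estimate $\mu(B(x,r))\le cr^{1/2}$ shows that a set of positive measure has dimension at least $1/2$. Makarov \cite{M} proved that the correct bound is $1$. In fact $\mu$ is absolutely continuous with respect to the Hausdorff measure with gauge $r\exp(A\sqrt{\log(1/r)\log\log\log(1/r)})$. For $n=2$ and $1<p<2$ the lower bound $1$ was obtained by Bennewitz and Lewis \cite{BL} for quasicircles, and by Lewis, Nystr\"om and Poggi-Corradini \cite{LNP} for simply connected domains. Lewis \cite{L15} later sharpened these results.

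For $n\ge3$ the general theorems we know of are upper bounds. We mention the theorem of Bourgain \cite{B} for $p=2$, and that of Akman, Lewis and Vogel \cite{ALV15}, by which $\mu$ is carried by a set of $\sigma$-finite $(n-1)$-dimensional measure when $p\ge n$. Examples of Wolff \cite{W} and of Lewis, Nystr\"om and Vogel \cite{LNV} show that $n-1$ is not a lower bound, even for very flat topological hypersurfaces. The bound one can hope for from connectedness is again $1$. The natural range is $p>n-1$, since otherwise smooth arcs have zero $p$-capacity. In this range Lewis and Nystr\"om \cite{LN} developed a boundary theory near Reifenberg flat curves. For general continua we know of no lower bound beyond the one which follows from H\"older continuity of $u$, namely $n-p+\delta$ for some unspecified $\delta>0$ when $p\le n$.

No pointwise estimate can give the bound $1$. Indeed, Akman, Lewis and Vogel \cite[Theorem A]{ALV} proved that the positive $p$-harmonic function in the complement of a ray which vanishes on the ray is homogeneous of degree $1-(n-1)/p$. So at the tip $x$ of a slit,
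\begin{equation}\label{1.2}
\mu(B(x,r))\approx r^{(n-1)/p}.
\end{equation}
Thus one faces in space the same gap that separates Beurling's estimate from Makarov's theorem.

Here we prove the lower bound $1$ when $n=3$ and $2<p\le3$. This is the range $n-1<p\le n$ which corresponds to $1<p\le2$ in the plane. Some notation is needed for the statements. We write $B(x,r)$ for the open ball, $d(\cdot,\cdot)$ for Euclidean distance, $\Hs^h$ for Hausdorff measure with gauge $h$, and $\Hs^k$ when $h(r)=r^k$, normalized as length and area for $k=1,2$. Put
\[
\Hs^1_\infty(F)=\inf\Big\{\sum_j r_j:\ F\subset\bigcup_jB(x_j,r_j)\Big\}.
\]
Fix a number $\Lambda\ge1$ such that
\begin{equation}\label{1.3}
\diam\Om\le\Lambda\quad\text{and}\quad
\min\{d(E_0,E_1),\ \diam E_0,\ \diam E_1\}\ge1/\Lambda .
\end{equation}
Our first result is the following.

\begin{mytheorem}\label{thmA}
Let $2<p<3$ and let $\Om\subset\R^3$ be a ring satisfying \eqref{1.3}. There is $c=c(p,\Lambda)$ such that
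\begin{equation}\label{1.4}
\mu(F)\le c\,\Hs^1_\infty(F)^{3-p}\quad\text{for every Borel set }F\subset\R^3.
\end{equation}
In particular $\mu(F)=0$ whenever $\Hs^1(F)=0$.
\end{mytheorem}

\begin{remark}
If $E_0$ has finite length, then by \eqref{1.4} $\mu$ has a density with respect to length, which lies in weak $L^{1/(p-2)}$. David, Feneuil and Mayboroda \cite[Section 1.1]{DFM} suggested that $p$-harmonic measure on low dimensional Lipschitz graphs might be absolutely continuous for suitable $p$. Theorem \ref{thmA} shows that for curves in $\R^3$ and $2<p<3$ this requires no flatness, Ahlfors regularity or rectifiability.
\end{remark}

When $p=3$ the equation is conformally invariant, as it is in Makarov's setting, and \eqref{1.4} says nothing. Our second result covers this case.

\begin{mytheorem}\label{thmB}
Let $p=3$ and let $\Om\subset\R^3$ be a ring satisfying \eqref{1.3}. There is $A=A(\Lambda)$ such that, with
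\[
h(r)=r\exp\Big(A\sqrt{\log(1/r)\log\log(1/r)}\Big)\quad\text{for small }r>0,
\]
we have $\limsup_{r\to0}\mu(B(x,r))/h(r)<\infty$ for $\mu$ almost every $x$. Consequently $\mu(F)=0$ whenever $\Hs^h(F)=0$.
\end{mytheorem}

\begin{remark}\label{rmk2}
By Theorems \ref{thmA} and \ref{thmB}, for $2<p\le3$ every set of positive $\mu$ measure has Hausdorff dimension at least one. A line segment shows that this is sharp. Connectedness cannot be omitted, since a self-similar Cantor set of dimension between $3-p$ and $1$ carries a $p$-harmonic measure.

The conclusions about null sets do not depend on the particular function $u$. They hold for the measure associated with any $\hat u>0$ which is $p$-harmonic in $O\cap N$ and tends to $0$ at $\partial O$, where $O\subset\R^3$ is a domain bounded by a continuum and $N$ is a neighborhood of $\partial O$. This is shown at the end of section \ref{sec2}.
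\end{remark}

\subsection{Outline of the proofs of Theorems \ref{thmA} and \ref{thmB}}
Our plan loosely resembles the way the exponent behind \eqref{1.2} is found in \cite[Section 4]{ALV}. The authors of that paper thicken the slit, and use an integral identity to control an integral of the gradient independently of the thickness. They express the pieces of this integral through values of $u$ by comparison with the solution for a line $\ell$, which in $\R^3$ is
\begin{equation}\label{1.5}
d(x,\ell)^\theta,\qquad\theta=\frac{p-2}{p-1}.
\end{equation}
The exponent is then forced by the size of the integral.

Their identity is of Rellich--Hadamard type, and its integrand has one sign because the thickened slit is convex. For a general continuum we need another identity and another source for the sign. We use \eqref{3.8}, in which the only unfavorable term is the Gauss curvature of the level surfaces. These surfaces are connected, so by the Gauss--Bonnet theorem this term integrates to at most $4\pi$ on each of them, however closely the surface surrounds $E_0$. This combination of Bochner's formula with the Gauss--Bonnet theorem is borrowed from work on scalar curvature: see Jezierski and Kijowski \cite{JK}, Stern \cite{S}, Munteanu and Wang \cite{MuW}, and for $p$-harmonic functions \cite{AMMO,CCLT,HMT}. We need a version with a weight, which we obtain from Fenchel's theorem.

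For $p<3$, put $v=u^{1/\theta}$. We show that
\[
\int_{\{0<u<1/4\}}\frac{|\nabla|\nabla v||^2}{|\nabla v|}\,dx\le c(p,\Lambda).
\]
The integrand vanishes identically only for multiples of \eqref{1.5}. Given $F$, we thicken $E_0$ by adding balls which cover $F$, a device also used by Jones and Wolff \cite{JW}. This can only increase the measure of the union of the balls. Near each ball the new solution differs from \eqref{1.5}, so each ball uses up a definite part of the integral, and \eqref{1.4} follows from H\"older's inequality.

For $p=3$ the integral may diverge. We use the weight $d(x,E_0)^{-\ep}$ instead, and find that $u$ obeys on average the bound suggested by \eqref{1.5}, up to an error of order $\ep^2$ in the exponent. As in the planar theory of integral means, such an estimate gives Theorem \ref{thmB}.

Section \ref{section2} collects standard estimates. The integral inequality is proved in section \ref{sec3}, Theorem \ref{thmA} in section \ref{sec4}, and Theorem \ref{thmB} in section \ref{sec5}. Section \ref{sec6} lists what is left open.

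\section{Basic estimates for $p$-harmonic functions}\label{sec2}\label{section2}

From now on $n=3$ and $2<p\le3$. The letter $c$ stands for a constant $\ge1$ which depends only on $p$ and $\Lambda$ and may change from line to line. We write $a\approx b$ if $b/c\le a\le cb$. The norm of a matrix is its Hilbert--Schmidt norm.

If $u\equiv i\in\{0,1\}$ on a component of $\Om$, we move that component into $E_i$. This preserves $u$, $\mu$, \eqref{1.3} and the connectedness of $E_i$. So we may assume that $\Om=\{0<u<1\}$. We put $d(x)=d(x,E_0)$.

For $0<s<1$ the sets $\{u<s\}$ and $\{u>s\}$ are connected, since a component containing neither $E_0$ nor $E_1$ would violate the maximum principle. By the strong minimum principle $\{u\le s\}$ is the closure of $\{u<s\}$, so it is connected too.

\begin{lemma}\label{lem2.1}
Let $w>0$ be $p$-harmonic in $B(x,4r)$. Then $w$ is $C^1$, and
\[
w\approx w(x),\qquad|\nabla w|\le c\,w(x)/r\qquad\text{in }B(x,2r).
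\]
Moreover $w$ is $C^\infty$ where $\nabla w\ne0$. A locally uniform limit of $p$-harmonic functions is $p$-harmonic. The convergence holds locally in $C^1$, and locally in $C^2$ on the set where the gradient of the limit is not zero.
\end{lemma}

\begin{proof}
Harnack's inequality and the statement on limits are in \cite[Chapters 3, 6]{HKM}. The rest follows from the $C^{1,\beta}$ estimates of \cite{D,L83} and Schauder theory.
\end{proof}

\begin{lemma}\label{lem2.2}
There are $\alpha\in(0,1)$ and $r_0\in(0,\frac1{100\Lambda})$, depending only on $p,\Lambda$, such that $u\in W^{1,p}_{\rm loc}(\R^3)$, $|u(y)-u(z)|\le c|y-z|^\alpha$ on $\R^3$, and $u<1/4$ where $d\le8r_0$. If $x\in E_0$, $0<r\le4r_0$ and $2\le q\le3$, then
\begin{align}
|u(y)-u(z)|&\le c\,(|y-z|/r)^\alpha\max_{\bar B(x,2r)}u\quad\text{for }y,z\in B(x,3r/2),\label{2.1}\\
\mu(\bar B(x,r))&\le c\,r^{3-p}\max_{\bar B(x,2r)}u^{p-1},\label{2.2}\\
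\max_{\bar B(x,r)}u^q&\le c\,r^{-3}\int_{B(x,2r)}u^q\,dy.\label{2.3}
\end{align}
If $f$ is Lipschitz with compact support in $\Om$, then
\begin{equation}\label{2.4}
\int|f|^pd^{-p}\,dx\le c\int|\nabla f|^p\,dx.
\end{equation}
\end{lemma}

\begin{proof}
A sphere of radius less than $1/(2\Lambda)$ with center in $E_i$ meets $E_i$. Since $p>2$, Sobolev's embedding on such spheres shows that $E_0$ and $E_1$ are uniformly $p$-fat at these scales. By \eqref{1.3}, $\R^3\setminus\Om$ is then uniformly $p$-fat at all scales, with constant depending only on $p,\Lambda$. The H\"older estimates now follow from \cite[Chapter 6]{HKM}, and \eqref{2.4} from the Hardy inequality of Lewis \cite{L88}. Inequality \eqref{2.2} follows from \eqref{1.1} and Caccioppoli's inequality; see also \cite[Section 2]{ALV}. Finally \eqref{2.3} is the local bound for nonnegative subsolutions in \cite[Chapter 3]{HKM}.
\end{proof}

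Using $\phi=\int_u^1\Psi(s)\,ds$ in \eqref{1.1}, first for $\Psi\in C_0^\infty(0,1)$, we get
\begin{equation}\label{2.5}
\int_\Om\Psi(u)|\nabla u|^p\,dx=\mu(E_0)\int_0^1\Psi\,ds\quad\text{for Borel }\Psi\ge0.
\end{equation}
Thus $\mu(E_0)=\int|\nabla u|^p$ is the least $p$-energy of a function equal to $0$ on $E_0$ and $1$ on $E_1$. In particular $\mu(E_0)\le c$, and the total mass does not decrease when $E_0$ is enlarged. We also need the following familiar comparison.

\begin{lemma}\label{lem2.3}
Let $O$ be open and $E$ closed. Let $0\le u_1\le u_2$ be continuous functions in $W^{1,p}_{\rm loc}(O)$ which vanish on $O\cap E$ and are $p$-harmonic in $O\setminus E$. Then the measures associated with them as in \eqref{1.1} satisfy $\mu_1\le\mu_2$ in $O$.
\end{lemma}

\begin{proof}
Put $w=u_2-u_1$ and $V=|\nabla u_2|^{p-2}\nabla u_2-|\nabla u_1|^{p-2}\nabla u_1$, so that $\lan V,\nabla w\ran\ge0$. If $0\le\phi\in C_0^\infty(O)$ and $t>0$, then $\phi\min(w/t,1)\in W^{1,p}_0(O\setminus E)$. Hence $\int\min(w/t,1)\lan V,\nabla\phi\ran\,dx\le0$. Since $V=0$ almost everywhere on $\{w=0\}$, letting $t\to0$ gives $\int\phi\,d\mu_1\le\int\phi\,d\mu_2$.
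\end{proof}

To justify the last part of Remark \ref{rmk2}, take $E_0=\R^3\setminus O$. Let $E_1$ be a closed ball in $O$ if $O$ is bounded, and the complement of a large open ball otherwise. Then $u>0$ in $O$. For small $s$ the set $\{0<u\le s\}$ lies in $N$, and $\hat u\le Cu$ on $\{u=s\}$ for some $C$. The same inequality holds in $\{0<u<s\}$ by the comparison principle, so Lemma \ref{lem2.3} applies.

\section{An integral inequality for connected level surfaces}\label{sec3}

For a surface in $\R^3$ we denote the second fundamental form by $\II$, its trace by $H$, and its determinant by $\K$. Thus $2\K=H^2-|\II|^2\le H^2/2$.

\begin{lemma}\label{lem3.1}
Let $\Sigma\subset\R^3$ be a smooth compact connected surface without boundary, and let $\vp\ge0$ be smooth near $\Sigma$. Then
\[
\int_\Sigma\K\vp\,d\Hs^2\le4\pi\min_\Sigma\vp+4\int_\Sigma\big(|\II||\nabla\vp|+|\nabla^2\vp|\big)\,d\Hs^2 .
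\]
\end{lemma}

\begin{proof}
The left side equals $\int_0^\infty\int_{S_t}\K\,d\Hs^2dt$, where $S_t=\Sigma\cap\{\vp\ge t\}$. For $t\le\min_\Sigma\vp$ the inner integral is $2\pi\chi(\Sigma)\le4\pi$.

Let $t>\min_\Sigma\vp$ be a regular value of $\vp|_\Sigma$. Since $\Sigma$ is connected, each component of $S_t$ has nonempty boundary. So $\chi(S_t)$ is at most the number of closed curves in $\partial S_t$. By Fenchel's theorem each of these has total curvature at least $2\pi$. Let $\mathbf k$ be the curvature vector of $\partial S_t$ in $\R^3$, and $k_g,k_n$ its geodesic and normal parts. The Gauss--Bonnet theorem gives
\[
\int_{S_t}\K\,d\Hs^2=2\pi\chi(S_t)-\int_{\partial S_t}k_g\,d\Hs^1\le2\int_{\partial S_t}|\mathbf k|\,d\Hs^1 .
\]
Differentiating $\vp=t$ twice along $\partial S_t$ we get $|\lan\nabla\vp,\mathbf k\ran|\le|\nabla^2\vp|$. Also $|k_n|\le|\II|$, and the tangential gradient $\nabla_\Sigma\vp$ is perpendicular to $\partial S_t$. Hence $|k_g||\nabla_\Sigma\vp|\le|\nabla^2\vp|+|\II||\nabla\vp|$, and so
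\[
|\mathbf k||\nabla_\Sigma\vp|\le|\nabla^2\vp|+2|\II||\nabla\vp|.
\]
Sard's theorem and the coarea formula on $\Sigma$ finish the proof.
\end{proof}

In $\Om$ put $g=|\nabla u|$. Where $g>0$, put $\n=\nabla u/g$, $g_\n=\lan\nabla g,\n\ran$ and $\nabla_Tg=\nabla g-g_\n\n$. Any integrand containing one of these quantities, or $\nabla g$, is taken to be zero on $\{g=0\}$.

\begin{lemma}\label{lem3.2}
We have $u\in W^{2,2}_{\rm loc}(\Om)$, and
\begin{equation}\label{3.1}
\int_{B(x,r)}|\nabla^2u|^2\,dy\le c\,r^{-2}\int_{B(x,2r)}g^2\,dy\quad\text{if }\bar B(x,2r)\subset\Om.
\end{equation}
Let $0\le\Phi\in C_0^\infty(0,1)$. Let $\vp\in C^\infty(\Om)$ satisfy $0\le\vp\le\omega(u)$, where $\omega$ is continuous on $(0,1)$. Then
\begin{multline}\label{3.2}
\int\Phi(u)\vp\,\frac{|\nabla_Tg|^2+(p-1)g_\n^2}{g}\,dx+(p-1)\int\Phi'(u)\vp\,g\,g_\n\,dx\\
\le8\pi\int_0^1\Phi\,\omega\,ds+10\int\Phi(u)\big(|\nabla^2u||\nabla\vp|+g|\nabla^2\vp|\big)\,dx .
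\end{multline}
\end{lemma}

\begin{proof}
Since $u$ need not be smooth at its critical points, we regularize the equation, as is done in \cite{AMMO}. Choose $0<a<b<1$ with $\operatorname{supp}\Phi\subset(a,b)$. Put $G=\{a\le u\le b\}$, and let $O$ be a smooth open set with $G\subset O\Subset\Om$. Let $w=w_j$ minimize $\int_O(j^{-2}+|\nabla w|^2)^{p/2}dx$ subject to $w-u\in W_0^{1,p}(O)$. Then $w_j\in C^\infty(O)$ and $w_j\to u$ locally in $C^1$; see \cite{D,L83}. By Schauder theory the convergence is locally in $C^2$ where $\nabla u\ne0$.

Until the last paragraph of the proof, $g$ and $\n$ refer to $w$, and $\II$, $H=\dv\n$, $\K$ refer to the level surfaces of $w$. Where $g>0$ we have
\begin{equation}\label{3.3}
\Delta w=gH+g_\n,\qquad|\nabla^2w|^2=g^2|\II|^2+2|\nabla_Tg|^2+g_\n^2 .
\end{equation}
Put $q=2+(p-2)g^2/(g^2+j^{-2})$, so that $2\le q\le3$. The Euler equation says that $\Delta w=0$ where $g=0$, and that elsewhere
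\begin{equation}\label{3.4}
\Delta w=-(q-2)g_\n,\qquad gH=-(q-1)g_\n .
\end{equation}
As $q-2\le(q-1)/2$, we get $(\Delta w)^2\le g^2H^2/4\le|\nabla^2w|^2/2$. Therefore
\begin{equation}\label{3.5}
\tfrac12|\nabla^2w|^2\le|\nabla^2w|^2-(\Delta w)^2=\dv\big(\nabla^2w\,\nabla w-\Delta w\,\nabla w\big).
\end{equation}
Multiplying by the square of a cutoff function and integrating by parts gives \eqref{3.1} for $w_j$. So $\nabla^2w_j$ is bounded in $L^2(G)$. Since $G$ can be taken to contain any given compact subset of $\Om$, \eqref{3.1} follows on letting $j\to\infty$.

Next, where $g>0$ define
\begin{equation}\label{3.6}
X=\nabla g-(\Delta w)\n=\nabla_Tg+(q-1)g_\n\n .
\end{equation}
Note that $|X|\le2|\nabla^2w|$. Bochner's formula $g\Delta g+|\nabla g|^2=|\nabla^2w|^2+\lan\nabla w,\nabla\Delta w\ran$ and \eqref{3.3} give
\begin{equation}\label{3.7}
\dv X=\frac{|\nabla^2w|^2-|\nabla g|^2}{g}-H\Delta w=g(|\II|^2-H^2)+\frac{|\nabla_Tg|^2}{g}-Hg_\n .
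\end{equation}
By \eqref{3.4} this is the identity
\begin{equation}\label{3.8}
\dv X=\frac{|\nabla_Tg|^2+(q-1)g_\n^2}{g}-2\K g .
\end{equation}
The right side is nonnegative, because $2\K g\le gH^2/2=(q-1)^2g_\n^2/(2g)$ and $q\le3$.

For large $j$ the function $\phi$ which equals $\Phi(w)\vp$ in $G$ and zero elsewhere is smooth, with compact support in $\{a<u<b\}$. Multiply $\dv X$ by $\phi\min\{1,(g/\delta-1)_+\}$ and integrate by parts. Since $\lan X,\nabla g\ran\ge0$, monotone convergence as $\delta\to0$ yields
\begin{equation}\label{3.9}
\int_{\{g>0\}}\phi\dv X\,dx\le-\int_{\{g>0\}}\lan X,\nabla\phi\ran\,dx .
\end{equation}

We claim that, for large $j$, the surface $\Sigma_s=G\cap\{w=s\}$ is connected whenever $s\in\operatorname{supp}\Phi$ is a regular value of $w$. Indeed $\Sigma_s$ is a smooth compact surface in $\{a<u<b\}$. If it had two or more components, then $\R^3\setminus\Sigma_s$ would have at least three. One of these, say $V$, would miss both of the connected sets $\{u<a\}$ and $\{u>b\}$. Then $V\subset G$ and $w=s$ on $\partial V$, so $w\equiv s$ in $V$ by the maximum principle. This is impossible, as $V$ does not meet $\Sigma_s$.

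We now write the left side of \eqref{3.9} by the coarea formula, insert \eqref{3.8}, and apply Lemma \ref{lem3.1} on $\Sigma_s$. By Sard's theorem this is allowed for almost every $s$. Since $g|\II|\le|\nabla^2w|$, we obtain
\begin{multline}\label{3.10}
\int_G\phi\,\frac{|\nabla_Tg|^2+(q-1)g_\n^2}{g}\,dx+\int_G\lan X,\nabla\phi\ran\,dx\\
\le8\pi\int_0^1\Phi(s)\min_{\Sigma_s}\vp\,ds+8\int_G\Phi(w)\big(|\nabla^2w||\nabla\vp|+g|\nabla^2\vp|\big)\,dx .
\end{multline}

It remains to let $j\to\infty$. From \eqref{3.3}, \eqref{3.4} and \eqref{3.8},
\[
|\nabla^2w|^2/g\le\dv X+5|\nabla g|^2/g .
\]
Apply \eqref{3.9} and \eqref{3.10} with $\vp=1$, and with $\Phi$ replaced by a function in $C_0^\infty(a,b)$ which equals $1$ on a sufficiently large subinterval. We see that $\int|\nabla^2w_j|^2/|\nabla w_j|\,dx$ stays bounded on each compact subset of $\{a<u<b\}$. Here we use that $\nabla^2w_j=0$ almost everywhere on $\{\nabla w_j=0\}$. By Schwarz's inequality, $\nabla^2w_j\to0$ in $L^1$ on the part of such a compact set where $\nabla u=0$. On the remaining part we have pointwise convergence, $q\to p$, and a bound in $L^2$. Hence the second and last integrals in \eqref{3.10} converge to the corresponding integrals for $u$. Fatou's lemma applies to the first, and $\min_{\Sigma_s}\vp\le\omega(s)+o(1)$ uniformly on $\operatorname{supp}\Phi$. In the limit $\lan X,\nabla u\ran=(p-1)gg_\n$ and $|X|\le2|\nabla^2u|$, so we arrive at \eqref{3.2}.
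\end{proof}

We record two more identities. The maps $\xi\mapsto|\xi|\xi$ and $\xi\mapsto|\xi|(\log|\xi|)\xi$ are $C^1$, with zero derivative at the origin. Also $u\in C^1(\Om)\cap W^{2,2}_{\rm loc}(\Om)$, and $\Delta u=-(p-2)g_\n$ where $g>0$. So by the chain rule, weakly in $\Om$,
\begin{align}
\dv(g\nabla u)&=(3-p)\,g\,g_\n,\label{3.11}\\
\dv(g\log g\,\nabla u)&=g\,g_\n\qquad\text{if }p=3.\label{3.12}
\end{align}
For the rest of the paper we fix smooth functions $\zeta,\eta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,1/4]$, $\zeta=0$ on $[1/2,\infty)$, $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$.

\section{Proof of Theorem \ref{thmA}}\label{sec4}

In this section $2<p<3$. Put $\gamma=1/(p-2)>1$, $v=u^{1/\theta}=u^{1+\gamma}$, and
\begin{equation}\label{4.1}
\D=\frac{|\nabla|\nabla v||^2}{|\nabla v|}=(1+\gamma)\,\frac{u^\gamma}{g}\,\Big|\nabla g+\frac{\gamma g^2}{u}\,\n\Big|^2 ,
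\end{equation}
with $\D=0$ outside $\Om\cap\{g>0\}$. The first lemma is the bound which does not depend on the thickness or shape of $E_0$.

\begin{lemma}\label{lem4.1}
We have $\displaystyle\int_{\{u<1/4\}}\D\,dx\le c$.
\end{lemma}

\begin{proof}
Let $0<\delta<\tau<1/20$. For $s>\tau$ put
\[
\Phi(s)=(s-\tau)^\gamma\zeta(s)\,\eta\Big(\frac{s-\tau}\delta\Big),\qquad
\Psi=\frac{2\gamma\Phi}{s-\tau}-\Phi',\qquad
R=\frac{\gamma^2\Phi}{(s-\tau)^2}-\frac{\Psi'}{3-p},
\]
and let these functions vanish for $s\le\tau$. We use \eqref{3.2} with $\vp=\omega=1$, complete the square in $g_\n$, and then integrate by parts using \eqref{3.11}. This gives
\begin{align*}
\int\frac{\Phi(u)}{g}\Big|\nabla g+\frac{\gamma g^2}{u-\tau}\n\Big|^2dx
&\le8\pi+(p-1)\int\Big(\Psi(u)gg_\n+\frac{\gamma^2\Phi(u)}{(u-\tau)^2}g^3\Big)dx\\
&=8\pi+(p-1)\int R(u)\,g^3\,dx .
\end{align*}
On $[\tau+2\delta,1/4]$ we have $\Psi=\gamma(s-\tau)^{\gamma-1}$. Since $\gamma-1=(3-p)\gamma$, it follows that $R=0$ there. On $[1/4,1/2]$ we have $|R|\le c$, and $g\le c$ on $\{1/4\le u\le1/2\}$ by Lemmas \ref{lem2.1} and \ref{lem2.2}.

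The only other interval on which $R$ can be nonzero is $[\tau+\delta,\tau+2\delta]$, where $|R|\le c\delta^{\gamma-2}$. By \eqref{2.5} its contribution is at most
\[
c\,\delta^{\gamma-1}\max_{\{\tau\le u\le1/2\}}g^{3-p},
\]
which tends to zero with $\delta$. We let $\delta\to0$ and then $\tau\to0$, and use Fatou's lemma and \eqref{4.1}.
\end{proof}

Next we show that $\D$ controls $v$ at any scale at which $u$ grows differently from \eqref{1.5}. For $x\in E_0$ put $M(x,t)=\max_{\bar B(x,t)}v$.

\begin{lemma}\label{lem4.2}
There is $c_*=c_*(p,\Lambda)\ge1$ with the following property. If $x\in E_0$, $0<t\le r_0$, and
\begin{equation}\label{4.2}
16\,M(x,t/2)\le M(x,t),\qquad M(x,2t)\le16\,M(x,t),
\end{equation}
then
\[
M(x,t)\le c_*\int_{W(x,t)}\D\,dy,\quad\text{where }W(x,t)=\{y\in B(x,2t):d(y)\ge t/c_*\}.
\]
\end{lemma}

\begin{proof}
The integral of $\D$ is unchanged by translations and dilations of $\R^3$, and is homogeneous of degree one in $v$. So if the lemma is false, there are rescaled functions $v_k$, with $x=0$, $t=1$ and $M(0,1)=1$, which satisfy \eqref{4.2} and violate the conclusion with $c_*=k$.

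By \eqref{2.1} a subsequence converges uniformly in $B=B(0,3/2)$ to a continuous function, which we again call $v$. We have
\begin{equation}\label{4.3}
v(0)=0,\qquad\max_{\bar B(0,1)}v=1,\qquad\max_{\bar B(0,1/2)}v\le1/16 .
\end{equation}
By Lemma \ref{lem2.1}, $v^\theta$ is $p$-harmonic in $\{v>0\}$. Equivalently,
\begin{equation}\label{4.4}
\dv\big(v^{-1}|\nabla v|^{p-2}\nabla v\big)=0\quad\text{in }\{v>0\}.
\end{equation}
A compact subset of $\{v>0\}$ lies in the set $W(0,1)$ belonging to $v_k$ when $k$ is large. Hence, again by Lemma \ref{lem2.1}, $|\nabla v|$ is locally constant on $\{v>0,\nabla v\ne0\}$.

Let $O$ be a component of $\{v>0\}$ in $B$. Since $|\nabla v|$ is continuous, it equals a constant $\lambda$ in $O$. If $\lambda=0$, then $v$ is a positive constant in $O$, so $O=B$, contrary to $v(0)=0$. Thus $\lambda>0$, and $f=v/\lambda$ is smooth in $O$ with $|\nabla f|=1$.

We have $\nabla^2f\,\nabla f=0$, and $\Delta f=1/f$ by \eqref{4.4}. Bochner's formula then gives $|\nabla^2f|^2=1/f^2$. So the eigenvalues of $\nabla^2f$ on the plane perpendicular to $\nabla f$ are $1/f$ and $0$. It follows that the Hessian of $P=f^2/2$ has eigenvalues $1,1,0$ at every point of $O$. Both $\Delta P$ and $|\nabla^2P|^2$ are therefore constant, whence $0=\Delta|\nabla^2P|^2=2|\nabla^3P|^2$. So $P$ is a quadratic polynomial whose Hessian is an orthogonal projection of rank two. As $|\nabla P|^2=2P$, we conclude that $f=d(\cdot,\ell)$ in $O$ for some line $\ell$.

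Now $O$ is both open and closed in the connected set $B\setminus\ell$. Hence $v=\lambda\,d(\cdot,\ell)$ in $B$, and $0\in\ell$. Thus $v$ is homogeneous of degree one, which contradicts \eqref{4.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $F$ is a compact subset of $E_0$. In this proof $r_0$ and $c_*$ are the constants which correspond to $2\Lambda$. Let $\delta>\Hs^1_\infty(F)$. It suffices to prove $\mu(F)\le c\,\delta^{3-p}$, and since $\mu(E_0)\le c$ we may assume $128\,\delta\le r_0$.

Cover $F$ by finitely many balls whose radii have sum less than $\delta$. Cover each of these by at most eight closed dyadic cubes of side less than four times its radius, and keep the maximal cubes which meet $F$. We obtain cubes $Q_i$ which cover $F$, have disjoint interiors, and have sides $\ell_i$ with $\sum\ell_i\le32\delta$. Choose $x_i\in Q_i\cap F$ and put
\[
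B_i=\bar B(x_i,2\ell_i)\supset Q_i,\qquad U=\bigcup_iB_i,\qquad\tilde E_0=E_0\cup U .
\]
The pair $\tilde E_0,E_1$ defines a ring which satisfies \eqref{1.3} with $2\Lambda$. We mark the objects belonging to it with a tilde.

By the comparison principle $\tilde u\le u$. So Lemma \ref{lem2.3} gives $\tilde\mu\le\mu$ in $\R^3\setminus(U\cup E_1)$. On the other hand the total mass of $\tilde\mu$ is at least that of $\mu$, as noted after \eqref{2.5}. Hence $\mu(U)\le\tilde\mu(U)$. Put $M_i=\tilde M(x_i,4\ell_i)$, and note that $\tilde u^{p-1}=\tilde v^{p-2}$. From \eqref{2.2} and H\"older's inequality,
\begin{equation}\label{4.5}
\mu(F)\le\sum_i\tilde\mu(B_i)\le c\sum_i\ell_i^{3-p}M_i^{p-2}\le c\,\delta^{3-p}\Big(\sum_iM_i\Big)^{p-2}.
\end{equation}

It remains to show that $\sum M_i\le c$. Let $j(i)$ be the least integer $j\ge0$ for which $t=2^{j+2}\ell_i$ satisfies
\[
t>r_0\qquad\text{or}\qquad\tilde M(x_i,2t)\le16\,\tilde M(x_i,t),
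\]
and let $t_i$ be this value of $t$. By the minimality of $j(i)$,
\begin{equation}\label{4.6}
M_i\le16^{-j(i)}\tilde M(x_i,t_i).
\end{equation}
If $t_i>r_0$, then $M_i\le(4\ell_i/r_0)^4\le c\,\ell_i$. So these indices contribute at most $c$.

If $t_i\le r_0$, then \eqref{4.2} holds for $\tilde M$ at $(x_i,t_i)$. The second inequality holds by the choice of $t_i$. The first holds by minimality when $j(i)\ge1$, and because $\tilde v=0$ on $B_i$ when $j(i)=0$. So Lemma \ref{lem4.2} applies on $W_i=\tilde W(x_i,t_i)$, which is contained in $\{\tilde u<1/4\}$.

Fix $j$ and a point $y$. If $j(i)=j$ and $y\in W_i$, then $t_i\approx\tilde d(y)$. So $Q_i\subset B(y,c\,\tilde d(y))$ and $\ell_i\approx2^{-j}\tilde d(y)$. Comparing volumes, there are at most $c\,8^j$ such indices $i$. From \eqref{4.6} and Lemmas \ref{lem4.2} and \ref{lem4.1} we conclude that
\[
\sum_{t_i\le r_0}M_i\le c\sum_{j=0}^\infty16^{-j}\,8^j\int_{\{\tilde u<1/4\}}\tilde\D\,dy\le c .
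\]
Together with \eqref{4.5} this proves Theorem \ref{thmA}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec5}

In this section $p=3$, so $\theta=1/2$. For the function \eqref{1.5}, the integral in the next lemma converges locally exactly when $\kappa>2\ep$. The lemma says that no continuum does worse than a line, to first order in $\ep$.

\begin{lemma}\label{lem5.1}
There are $A_1\ge1$ and $\ep_0\in(0,\frac1{3A_1})$, depending only on $\Lambda$, such that if $0<\ep\le\ep_0$ and $\kappa=2\ep+A_1\ep^2$, then
\begin{equation}\label{5.1}
J:=\int_\Om u^{2+\kappa}\,d^{-3-\ep}\,dx\le c\,\ep^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
We first thicken $E_0$. For $0<\tau<1/2$ the function $(u-\tau)_+/(1-\tau)$ belongs to the ring with complementary sets $\{u\le\tau\}$ and $E_1$. By Lemma \ref{lem2.2} this ring satisfies \eqref{1.3} with a constant depending only on $\Lambda$. Also $d(\cdot,\{u\le\tau\})\le d$. By Fatou's lemma it is enough to prove \eqref{5.1} for these rings. So we may assume that
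\begin{equation}\label{5.2}
u\le L_0\,d\quad\text{for some finite }L_0,
\end{equation}
provided our constants do not depend on $L_0$. They will not depend on $A_1$ either, since until the last step we use only $2\ep<\kappa\le3\ep\le1$.

Let $\rho\in C^\infty(\R^3\setminus E_0)$ be a regularized distance, so that $\rho\approx d$, $|\nabla\rho|\le c$ and $|\nabla^2\rho|\le c/d$; see \cite[Chapter VI]{St}. Put $\vp=\rho^{-\ep}$. Then
\begin{equation}\label{5.3}
d\,|\nabla\vp|+d^2|\nabla^2\vp|\le c\,\ep\,\vp,\qquad\vp\le c\,u^{-\ep/\alpha},
\end{equation}
the last by Lemma \ref{lem2.2}. We take $\ep_0\le\alpha$. Define a measure $m$ on $\Om$ by
\[
dm=\zeta(u)\,u^{\kappa-1}\vp\,g^3\,dx,\qquad\text{and put}\quad I=m(\Om).
\]
By \eqref{5.2}, $\vp\le c\,L_0^\ep u^{-\ep}$. Since $\kappa>\ep$, \eqref{2.5} shows that $I<\infty$.

Apply \eqref{2.4} to $f=\zeta(u)(u^{(2+\kappa)/3}-\delta)_+\vp^{1/3}$, where $\delta>0$. By \eqref{5.3} we get
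\[
\int f^3d^{-3}\,dx\le c\,(I+1)+c\,\ep^3\int f^3d^{-3}\,dx .
\]
For small $\ep_0$ the last term can be absorbed. Letting $\delta\to0$, and recalling that $d\ge1/c$ on $\{u\ge1/4\}$, we obtain
\begin{equation}\label{5.4}
J\le c\,(I+1)<\infty .
\end{equation}

If $0<u(y)\le1/2$, then $B(y,d(y)/c)\subset\Om$ by Lemma \ref{lem2.2} and \eqref{1.3}. Using Lemma \ref{lem2.1} and \eqref{3.1} on a family of such balls with bounded overlap, we find that
\begin{equation}\label{5.5}
g\le c\,u/d\ \text{ on }\{0<u\le1/2\},\qquad\int_{\{0<u\le1/2\}}\Gamma\,dx\le c\,J,
\end{equation}
where
\[
\Gamma=u^{2+\kappa}d^{-3-\ep}+u^{1+\kappa}d^{-1-\ep}|\nabla^2u| .
\]
Similarly the integral of $\Gamma$ over $\{1/4\le u\le1/2\}$ is at most $c$. Where $g>0$ define
\[
b=\frac{u\,g_\n}{g^2},\qquad\beta=\frac{u\,\lan\nabla\rho,\n\ran}{g\,\rho}.
\]
These are the rates of change of $\log g$ and $\log\rho$ with respect to $\log u$ along gradient lines. For \eqref{1.5}, with $\rho=d$, they equal $-1$ and $2$. By \eqref{5.5},
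\begin{equation}\label{5.6}
\int(1+|b|+|\beta|)\,dm\le c\,J .
\end{equation}

We now derive three relations between the integrals of $b$ and $\beta$. In each of them a factor $\eta(u/\delta)$ is first inserted to make the support compact. The terms containing $\eta'$ are at most $c\int_{\{\delta<u<2\delta\}}\Gamma\,dx$, and this tends to zero with $\delta$ by \eqref{5.4} and \eqref{5.5}. The terms containing $\zeta'$ are at most $c$.

First use \eqref{3.2} with $\Phi(s)=\zeta(s)s^{1+\kappa}$ and $\omega(s)=c\,s^{-\ep/\alpha}$. Dropping $|\nabla_Tg|^2$, we get from \eqref{5.3} and \eqref{5.5} that
\[
2\int b^2\,dm+2(1+\kappa)\int b\,dm\le c\,\ep J+c .
\]
Since $b^2\ge-2b-1$, this and \eqref{5.6} give
\begin{equation}\label{5.7}
-\int b\,dm\le I+c\,\ep J+c .
\end{equation}

Second, put $L=\log(g\rho/u)$. By \eqref{3.11} and \eqref{3.12},
\[
\dv(L\,g\nabla u)=(b+\beta-1)\,g^3/u .
\]
On $\{0<u\le1/2\}$ we have $g\rho/u\le c$, so that $|L|g^2\le c\,u^2/d^2$ and $|\nabla(u^\kappa\vp)|\le c\,\ep\,u^\kappa\vp/d$ there. Testing with $\zeta(u)u^\kappa\vp$ we obtain
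\begin{equation}\label{5.8}
\Big|\int(b+\beta-1)\,dm\Big|\le c\,\ep J+c .
\end{equation}

Third, testing $\dv(g\nabla u)=0$ with the same function gives
\begin{equation}\label{5.9}
\Big|\kappa I-\ep\int\beta\,dm\Big|\le c .
\end{equation}

From \eqref{5.7} and \eqref{5.8} we have $\int\beta\,dm\le2I+c\,\ep J+c$. Inserting this in \eqref{5.9} and using \eqref{5.4}, we arrive at
\[
A_1\ep^2I=(\kappa-2\ep)I\le c_1\ep^2I+c_1,
\]
where $c_1$ depends only on $\Lambda$. Take $A_1=c_1+1$, and decrease $\ep_0$ so that $3A_1\ep_0<1$. As $I$ is finite, we get $I\le c_1\ep^{-2}$. Now \eqref{5.1} follows from \eqref{5.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $0<r\le r_0$, and let $\{x_i\}$ be a maximal $r$-separated subset of $E_0\cap\partial\Om$. Since $d\le8r$ in $B(x_i,8r)$, \eqref{2.2} and \eqref{2.3} give
\[
\mu(B(x_i,2r))^{1+\kappa/2}\le c\max_{\bar B(x_i,4r)}u^{2+\kappa}\le c\,r^\ep\int_{\Om\cap B(x_i,8r)}u^{2+\kappa}d^{-3-\ep}\,dy .
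\]
The balls $B(x_i,r)$ cover the support of $\mu$, and the balls $B(x_i,8r)$ have bounded overlap. Summing over $i$ and using Lemma \ref{lem5.1}, we get
\begin{equation}\label{5.10}
\int\mu(B(x,r))^{\kappa/2}\,d\mu(x)\le c\,\ep^{-2}r^\ep .
\end{equation}
For small $r$ put $N=\log(1/r)$, $\ep=\sqrt{(\log N)/N}$ and $A=A_1+3$. Then $h(r)=re^{A\ep N}$ and $\ep\le\kappa/2=\ep+A_1\ep^2/2$. By \eqref{5.10} and Chebyshev's inequality,
\[
\mu\{x:\mu(B(x,r))>h(r)\}\le c\,\ep^{-2}\exp\big((A_1/2-A)\ep^2N\big)\le c\,N^{-2}.
\]
This is summable over $r=2^{-k}$. By the Borel--Cantelli lemma, for $\mu$ almost every $x$ we have $\mu(B(x,2^{-k}))\le h(2^{-k})$ for all large $k$. Since $h$ is increasing and $h(2r)\le2h(r)$ for small $r$, the first assertion follows.

Finally, let $F_k$ be the set of $x\in F$ with $\mu(B(x,r))\le2h(r)$ for all $r\le2^{-k}$. A ball of sufficiently small radius $r$ which meets $F_k$ has $\mu$ measure at most $2h(2r)\le4h(r)$. So $\Hs^h(F)=0$ implies $\mu(F_k)=0$ for all large $k$, and hence $\mu(F)=0$.
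\end{proof}

\section{Closing Remarks}\label{sec6}

We do not know the best exponent in \eqref{1.4}. By Theorem \ref{thmA} and \eqref{1.2} it lies between $3-p$ and $2/p$, and both numbers tend to $1$ as $p\to2$. We also make no claim that the gauge in Theorem \ref{thmB} is optimal. In the proof of \eqref{5.7} we discarded the nonnegative terms $|\nabla_Tg|^2$ and $(b+1)^2$. So it is conceivable that $\mu$ is absolutely continuous with respect to $\Hs^1$ when $p=3$, although the corresponding statement for $n=p=2$ is false. Lemma \ref{lem4.1} cannot be used for this: if $E_0$ and $\R^3\setminus E_1$ are concentric balls, the integral in that lemma is finite only for $p<3$.

Our proofs do not cover $p>3$. The restriction is not only the technical one in \eqref{3.8}. The curvature term carries no weight precisely when we integrate $|\nabla u|^2$ over level surfaces, and this amounts to integrating $|\nabla u|^{3-p}$ against the flux $|\nabla u|^{p-1}d\Hs^2$. For $p>3$ this is a negative moment, which does not limit concentration.

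In $\R^n$, $n\ge4$, it is natural to ask whether $p$-harmonic measure on a continuum has dimension at least one when $n-1<p\le n$. Identity \eqref{3.8} remains valid, with $2\K$ replaced by the scalar curvature of the level sets. However, connectedness no longer bounds the integral of that curvature, and we leave this question open.

\begin{thebibliography}{AMMO}

\bibitem[AMMO]{AMMO} V. Agostiniani, C. Mantegazza, L. Mazzieri, F. Oronzio, \emph{Riemannian Penrose inequality via nonlinear potential theory}, arXiv:2205.11642.

\bibitem[ALV1]{ALV15} M. Akman, J. Lewis, A. Vogel, \emph{Hausdorff dimension and $\sigma$ finiteness of $p$ harmonic measures in space when $p\ge n$}, Nonlinear Anal. 129 (2015), 198--216.

\bibitem[ALV2]{ALV} M. Akman, J. Lewis, A. Vogel, \emph{Note on an eigenvalue problem with applications to a Minkowski type regularity problem in $\R^n$}, Calc. Var. Partial Differential Equations 59 (2020).

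\bibitem[BL]{BL} B. Bennewitz, J. Lewis, \emph{On the dimension of $p$-harmonic measure}, Ann. Acad. Sci. Fenn. Math. 30 (2005), 459--505.

\bibitem[B]{B} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

\bibitem[CCLT]{CCLT} P.-Y. Chan, J. Chu, M.-C. Lee, T.-Y. Tsang, \emph{Monotonicity of the $p$-Green functions}, Int. Math. Res. Not. (2024).

\bibitem[DFM]{DFM} G. David, J. Feneuil, S. Mayboroda, \emph{Dahlberg's theorem in higher co-dimension}, J. Funct. Anal. 276 (2019), 2731--2820.

\bibitem[D]{D} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem[HMT]{HMT} S. Hirsch, P. Miao, L.-F. Tam, \emph{Monotone quantities of $p$-harmonic functions and their applications}, Pure Appl. Math. Q. 20 (2024).

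\bibitem[JK]{JK} J. Jezierski, J. Kijowski, \emph{Positivity of total energy in general relativity}, Phys. Rev. D 36 (1987), 1041--1044.

\bibitem[JW]{JW} P. Jones, T. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988), 131--144.

\bibitem[L1]{L83} J. Lewis, \emph{Regularity of the derivatives of solutions to certain degenerate elliptic equations}, Indiana Univ. Math. J. 32 (1983), 849--858.

\bibitem[L2]{L88} J. Lewis, \emph{Uniformly fat sets}, Trans. Amer. Math. Soc. 308 (1988), 177--196.

\bibitem[L3]{L15} J. Lewis, \emph{$p$ harmonic measure in simply connected domains revisited}, Trans. Amer. Math. Soc. 367 (2015), 1543--1583.

\bibitem[LN]{LN} J. Lewis, K. Nystr\"om, \emph{Quasi-linear PDEs and low-dimensional sets}, J. Eur. Math. Soc. 20 (2018), 1689--1746.

\bibitem[LNP]{LNP} J. Lewis, K. Nystr\"om, P. Poggi-Corradini, \emph{$p$ harmonic measure in simply connected domains}, Ann. Inst. Fourier 61 (2011), 689--715.

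\bibitem[LNV]{LNV} J. Lewis, K. Nystr\"om, A. Vogel, \emph{On the dimension of $p$-harmonic measure in space}, J. Eur. Math. Soc. 15 (2013), 2197--2256.

\bibitem[M]{M} N. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. 51 (1985), 369--384.

\bibitem[MW]{MuW} O. Munteanu, J. Wang, \emph{Comparison theorems for 3D manifolds with scalar curvature bound}, Int. Math. Res. Not. (2023).

\bibitem[Stei]{St} E. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.

\bibitem[Ster]{S} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022), 259--269.

\bibitem[W]{W} T. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, Essays on Fourier analysis in honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

\end{thebibliography}

\end{document}
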